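\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Main}{Theorem}
\renewcommand\theMain{\Alph{Main}}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cA{\mathcal A}
\newcommand\cO{\mathcal O}
\newcommand\cV{\mathcal V}
\newcommand\h{\mathfrak h}
\newcommand\n{\mathfrak n}
\newcommand\bA{\mathbf A}
\newcommand\bB{\mathbf B}
\newcommand\bM{\mathbf M}
\newcommand\sH{\mathsf H}
\newcommand\sV{\mathsf V}
\newcommand\sF{\mathsf F}
\newcommand\sD{\mathsf D}
\newcommand\T{\mathsf T}
\newcommand\ep{\epsilon}
\newcommand\vir{\mathrm{vir}}
\newcommand\Ohat{\widehat\cO^{\,\vir}}
\newcommand\Mbar{\overline M}
\newcommand\GW{\mathrm{GW}}
\newcommand\DT{\mathrm{DT}}
\newcommand\DR{\mathrm{DR}}
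\newcommand\ch{\operatorname{ch}}
\newcommand\td{\operatorname{td}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Res{\operatorname{Res}}
\newcommand\RHom{R\!\operatorname{Hom}}
\newcommand\mean{\operatorname{mean}}
\newcommand\hot{\mathbin{\widehat\otimes}}
\newcommand\vac[1]{\langle #1\rangle}

\begin{document}

\title{Counting sheaves and maps on toric Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cao-Maulik-Toda conjectured that virtual counts of 1-dimensional sheaves on a Calabi-Yau 4-fold compute its genus 0 Gromov-Witten invariants.

For toric 4-folds we prove a correspondence in every genus and every curve class: the Euler characteristics of Oh-Thomas' twisted virtual structure sheaves resum the equivariant $\lambda_g$ integrals.

It comes from a correspondence with descendents, which conjugates the wall-crossing operators of the sheaf theory to the quantum double ramification Hamiltonians.

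We deduce the equivariant Cao-Maulik-Toda conjecture for these 4-folds, and a multiple cover formula for their $K$-theoretic invariants.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $X$ be a Calabi-Yau 4-fold, possibly noncompact. Let $M_\beta$ be the moduli space of compactly supported stable 1-dimensional sheaves $F$ with $[F]=\beta$ and $\chi(F)=1$. Following work of Borisov-Joyce \cite{BJ}, Oh-Thomas \cite{OT} gave $M_\beta$ an algebraic virtual cycle, of dimension 1, and a twisted virtual structure sheaf $\Ohat$. One wants to know what these classes count, and whether there is a 4-fold version of the Gromov-Witten/Donaldson-Thomas correspondence.

Cao-Maulik-Toda \cite{CMT} conjectured that the virtual cycle gives the genus 0 Gopakumar-Vafa invariants. Their conjecture does not involve $\Ohat$. Nor does it involve stable maps of genus $g\ge2$, whose virtual dimension $1-g$ is negative. But when a torus acts on $X$ preserving the 4-form, both carry infinitely many further invariants. We show that on a toric 4-fold these agree.

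\subsection*{Formal picture}
Over the locus of smooth genus $g$ curves, $M_\beta$ is fibred in Jacobians. The structure sheaf of the Jacobian pushes down to the exterior algebra of the dual Hodge bundle, whose Chern character begins with $\pm\lambda_g$. In the same way tautological line bundles push down to double ramification cycles \cite{BMP}. So we might hope to match $\Ohat$ with $\lambda_g$ integrals, and descendents with integrals over double ramification cycles. This is only motivation. It ignores thickened sheaves, multiple covers and contracted components, which account for nearly all of both sides.

\subsection*{Results}
Let $X$ be a smooth toric Calabi-Yau 4-fold which is either semi-projective or the total space of a sum of line bundles over $\PP^1$. Let $\T\cong(\C^*)^3$ be the subtorus fixing the 4-form, with equivariant parameters $\ep$. Using localisation, set
\[
\Omega_\beta(\ep):=\ch\,\chi\big(M_\beta,\Ohat\big),\qquad
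\GW_\beta(\ep):=\sum_{g\ge0}\int_{[\Mbar_g(X,\beta)]^\vir}(-1)^g\lambda_g .
\]
The genus $g$ term is a rational function of degree $2g-1$. We expand $\Omega_\beta$ in homogeneous rational functions too.

\begin{Main}\label{A}
There are orientations such that, for every $\beta\ne0$,
\[
\GW_\beta(\ep)\ =\ \sum_{k|\beta}\frac1{k^2}\,\Omega_{\beta/k}(k\ep).
\]
\end{Main}

The terms of degree $-1$ give the equivariant Cao-Maulik-Toda formula
\[
\int_{[\Mbar_0(X,\beta)]^\vir}1\ =\ \sum_{k|\beta}\frac1{k^3}\int_{[M_{\beta/k}]^\vir}1 .
\]

For any $n\in\Z$ there is a homology class counting semistable sheaves with $\chi(F)=n$ \cite{BKLT}. Let $\DT_{\beta,n}$ be the integral of $\sqrt{\td}(T^\vir)$ over it. When all semistable sheaves are stable this is $\ch\chi(\Ohat)$, by the virtual Riemann-Roch theorem of \cite{OT}.

\begin{Main}\label{B}
With the same orientations, $\displaystyle\DT_{\beta,n}(\ep)=\sum_{k|(\beta,n)}\frac1k\,\Omega_{\beta/k}(k\ep)$.
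\end{Main}

In particular the invariants of primitive classes $(\beta,n)$ do not depend on $n$.

Both results follow from one with descendents. In Section \ref{Lie} we recall a Lie algebra $\h$ of local functionals of a field with values in $H^*_\T(X)$. The descendent integrals over moduli of sheaves form elements of $\h$. For an ample line bundle $L$ we multiply their exponentials in order of slope, from 0 to 1, compose with $\otimes L$, and take the logarithm $\bA_L$. On the other side, let $\bB_L$ be the top degree part of the quantum double ramification Hamiltonian of $c_1(L)$ \cite{BR}.

\begin{Main}\label{C}
A single inner automorphism takes $\bA_L$ to $\bB_L$ for all $L$.
\end{Main}

The precise statement is Theorem \ref{main}, which also weights each sheaf by $\xi^{\chi(F)}$ for a root of unity $\xi$.

\subsection*{Earlier work}
The model for these results is the correspondence for toric 3-folds \cite{MOOP}. On 4-folds, Karpov-Thimm \cite{KT} have adapted Pardon's method to the stable pairs form of the Cao-Maulik-Toda conjectures, and Cao \cite{Ca} has treated a local projective plane. These results are cohomological and concern genus 0 and 1.

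The series $\GW_\beta$ is the residue of the Gromov-Witten series of the 5-fold $X\times\C$ where the weight of $\C$ vanishes. Brini-Schuler \cite{BS} proposed that such series are indices on the moduli spaces of membranes sought by Nekrasov-Okounkov \cite{NO}; see also \cite{Sch}. Theorem \ref{A} says that, for this residue, $M_\beta$ plays the role of that moduli space. For $X=K_{\PP^2}\times\C$ it is a form of Bousseau's refined correspondence \cite{Bou,BS}. For a local curve in degree 1 it is the residue of a conjecture of Giacchetto-Pandharipande-Schuler \cite{GPS}. We do not treat a nonzero fifth weight, nor 4-folds which are not toric.

We rely on three recent results: wall-crossing for DT$^4$ invariants \cite{BKLT}, orientability on noncompact 4-folds \cite{Ka}, and a formula for the double ramification cycle in terms of its top degree part \cite{BMP}. Each is stated where it is used.

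\subsection*{The proof}
We never describe the fixed loci of $M_\beta$. Instead we use the fact that the $\bA_L$ commute, as do the $\bB_L$, and show that commuting families are very rigid.

Section \ref{vertex} treats a single fixed point. There any commuting pair is conjugate to one made from a Hodge class, and we identify that class from its poles and its first derivative. Section \ref{recon} shows that the two theories then agree up to one unknown constant for each invariant curve and each multiplicity. Section \ref{flops} determines these constants using flops. Section \ref{roots} brings in the roots of unity.

\medskip\noindent\textbf{Notation.}
The proof passes through 4-folds which are not semi-projective. So from now on $X$ is any smooth quasi-projective toric 4-fold with $K_X\cong\cO_X$ which is covered by toric charts $\C^4$ and whose integral homology is free and even. Let $K$ be the fraction field of $H^*_\T(\mathrm{pt},\C)$.

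A \emph{vertex} is a fixed point $p$. Its tangent weights $\ep_1,\dots,\ep_4$ sum to zero and satisfy no other relation. We put $\kappa_p:=\ep_1\ep_2\ep_3\ep_4$. An \emph{edge} $e$ is an invariant $\PP^1$, with tangent weight $\ep_{p,e}$ at an end $p$. It is a \emph{conifold edge} if its normal degrees are $(-1,-1,0)$. Every compact $\T$-invariant curve is a union of edges.

A \emph{cycle} is a nonzero sum $d=\sum d_ee$ with $d_e\ge0$. We write $|d|=\sum d_e$, and $I(d)$ for the set of vertices on its support. Line bundles are equivariant, and $L_p:=c_1^\T(L)|_p$. Finally $b_j$ is the $j$th Bernoulli number and
\[
S(x):=\frac{\sinh(x/2)}{x/2},\qquad \Lambda(\ep):=\ep^g-\lambda_1\ep^{g-1}+\dots+(-1)^g\lambda_g .
\]

\section{Local functionals}\label{Lie}

\subsection{The Lie algebra}
Let $\cA$ be the ring of formal power series over $K$ in variables $u_p^{(i)}$, for $p$ a vertex and $i\ge0$. Let $\partial_p$ be the derivation $u_p^{(i)}\mapsto u_p^{(i+1)}$ which kills the other variables, and set $\partial=\sum\partial_p$. A monomial has a \emph{length} (its number of factors), an \emph{order} (its number of derivatives) and a \emph{weight} (their sum).

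We make $\cA$ a completed Heisenberg vertex algebra \cite{Kac}. That is, we define $f(x)\star g$ by applying
\[
\exp\Big(\sum_{p,i,j}\kappa_p\frac{(-1)^i(i+j+1)!}{x^{i+j+2}}\,\frac{\partial}{\partial u_p^{(i)}}\otimes\frac{\partial}{\partial u_p^{(j)}}\Big)
\]
to $f\otimes g$, then applying $e^{x\partial}\otimes1$, and then multiplying. Write $\oint f$ for the class of $f$ in $\h:=\cA/\partial\cA$. The formula
\[
\big[\textstyle\oint f,\,g\big]:=\Res_x f(x)\star g
\]
makes $\h$ a Lie algebra acting on $\cA$. The bracket of weights $N$ and $N'$ has weight $N+N'-1$. Its term with $m\ge1$ contractions raises the total order by $2m-1$. So $\h$ is pronilpotent, and brackets have zero constant term $f|_0$. The term with $m=1$ is the derivation $u_p\mapsto\kappa_p\,\partial(\delta f/\delta u_p)$.

We write $\partial_p$ also for the element $\oint u_p^2/2\kappa_p$, which acts as $\partial_p$, and put
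\[
\partial_L:=\sum\nolimits_pL_p\,\partial_p .
\]
\emph{Degree} refers to the grading with $\deg\ep=1$ and $\deg u_p^{(i)}=1-i$. The bracket has degree 1.

For $z\in K^\times$ let $\cA_p(z):=e^{zu_p}K[\![u_p',u_p'',\dots]\!]$ and $\h_p(z):=\cA_p(z)/\partial\cA_p(z)$. For a cycle $d$, possibly with rational coefficients, let
\[
z_p(d):=\sum_{e\ni p}\frac{d_e}{\ep_{p,e}},\qquad
\cA_d:=\widehat{\bigotimes_{p\in I(d)}}\cA_p\big(z_p(d)\big),\qquad
\h_d:=\cA_d/\partial\cA_d .
\]
The $1/\ep_j$ are linearly independent, so the $z_p(d)$ determine $d$ and are nonzero on $I(d)$.

\begin{Lemma}\label{free}
The space $\h_d$ embeds in $\h$ as the functionals $f$ of the $u_p$, $p\in I(d)$, such that $\partial f/\partial u_p=z_p(d)f$. It is the completion of a graded free module over $K[\partial_p:p\in I(d)]/(\partial)$.
\end{Lemma}

\begin{proof}
In either space $f$ is represented by $z_p(d)^{-1}\delta f/\delta u_p\in\cA_d$, for any $p\in I(d)$. This gives the first claim. For the second, $\partial_p$ is injective on $\cA_p(z)$ and raises order by exactly 1, so each factor is the completion of a free $K[\partial_p]$-module.
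\end{proof}

Thus $\n:=\prod_d\h_d\,Q^d$ is a Lie algebra. For an integer $r\ge1$ the substitution
\[
\Psi_r\colon\quad \ep\mapsto r\ep,\qquad u_p\mapsto r^2u_p,\qquad Q^d\mapsto Q^{rd}
\]
preserves brackets, takes $\h_d$ to $\h_{rd}$, and takes $\partial_L$ to $r\partial_L$.

\subsection{The vacuum}
Let $s$ be a formal variable and set
\[
\varrho(x):=-\frac{d^2}{dx^2}\log S(sx)=\frac{s^2}{4\sinh^2(sx/2)}-\frac1{x^2}=-\sum_{j\ge0}\frac{b_{j+2}}{j+2}\,\frac{s^{j+2}x^j}{j!}.
\]
Define $\vac f\in K[\![s]\!]$ by Wick's rule, with $\vac{u_p^{(i)}u_q^{(j)}}=\delta_{pq}\,\kappa_p(-1)^j\varrho^{(i+j)}(0)$.

\begin{Lemma}\label{trace}
The functional $\vac{\,\cdot\,}$ descends to $\h$ and vanishes on brackets.
\end{Lemma}

\begin{proof}
The covariance is translation invariant, so $\vac{\partial f}=0$. For polynomials $f,g$, Wick's rule writes $\vac{f(x)\star g}$ as a polynomial in $x^{-2}+\varrho(x)$ and its derivatives. This is a rational function of $e^{sx}$. Its only pole is at 1, and it has the same value at 0 and $\infty$. So its residue at $x=0$ vanishes.
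\end{proof}

\subsection{Centralisers}
Now fix one vertex and drop $p$ from the notation. Let $\h^+\subset\h$ be the image of the series in $u',u'',\dots$ with no constant term. It lies in weights $\ge4$.

For a function $\alpha(u)$, let $X_\alpha$ be the derivation commuting with $\partial$ such that $X_\alpha u=\alpha u'$. The lowest order term of $\ad\oint e^{zu}$ is $\kappa X^z$, where $X^z:=X_{z^2e^{zu}}$.

\begin{Lemma}\label{hopf}
Let $z,w\ne0$ and let $H\in\h(w)$ have nonzero constant term.
\begin{enumerate}
\item[(a)] $H$ acts injectively on $\cA(z)$.
\item[(b)] If $f\in\h(z)$ commutes with $H$ and $f|_0=0$, then $f=0$.
\item[(c)] $X^z\colon\h^+\to\h(z)$ is injective. Its image has no terms of length $\le2$, and contains no element whose term of least length is $\oint(u'')^g$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (a) and (b) we pass to terms of lowest order and so replace $H$ by $X^w$. If $u^{(n)}$ is the highest derivative in $f$, then $X^wf$ involves $u^{(n+1)}$. This proves (a).

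Put $D_\alpha:=X_\alpha-\alpha\partial$. Integration by parts gives
\[
\frac{\delta}{\delta u}X_\alpha f=D_\alpha\frac{\delta f}{\delta u}.
\]
We have $D_\alpha u=0$ and $D_\alpha u'=\alpha'(u')^2$. For $n\ge2$, $D_\alpha u^{(n)}$ is $(n+1)\alpha'u'u^{(n)}$ plus a function of lower derivatives. Order the monomials in $u',u'',\dots$ lexicographically, highest derivative first. If $\alpha'\ne0$ and $\gamma$ has leading monomial $m\ne1$, it follows that $D_\alpha\gamma$ has leading monomial $u'm$. So if $f\in\h$ has positive order and $X_\alpha f=0$, then $\delta f/\delta u=0$ and $f=0$. This proves (b).

Let $P\in\h^+$ have term of least length $P_0$. Since $X_1=\partial$ vanishes on $\h$, the term of least length in $X^zP$ is $z^3X_uP_0$. This is nonzero and has length $\ge3$. The leading monomial of its variational derivative is divisible by $u'$, whereas that of $\oint(u'')^g$ is $u^{(4)}(u'')^{g-2}$. This proves (c).
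\end{proof}

\section{Sheaves}\label{sheaves}

\subsection{Descendents}
For a family $F$ of compactly supported sheaves of dimension $\le1$, let $v_k(F)$ be the degree $k$ part of $\ch(F)\sqrt{\td X}$, and set
\[
\cV(F):=\exp\Big(\sum_p\sum_{k\ge3}\frac{v_k(F)|_p}{\kappa_p}\,u_p^{(k-3)}\Big).
\]
This generates all descendents. It is multiplicative in direct sums, and $\cV(F\otimes L)=e^{\partial_L}\cV(F)$. On a connected $\T$-fixed family with cycle $d$ we have $v_3|_p=\kappa_pz_p(d)$, so there $\cV(F)$ takes values in $\cA_d$. Riemann-Roch gives
\[
\ch_m\RHom(F,G)=\sum_p\kappa_p^{-1}\sum_{k+l=m+4}(-1)^kv_k(F)v_l(G)|_p .
\]
Substituting this into the definitions of $\star$ and $\vac{\,\cdot\,}$, we find
\begin{align}
\cV(F)(x)\star\cV(G)&=c_{-1/x}\big(\RHom(F,G)\big)\cdot e^{x\partial}\cV(F)\cdot\cV(G),\label{ope}\\
\vac{\cV(F)}&=\prod\nolimits_iS(sr_i)^{1/2},\label{Ahat}
\end{align}
where the $r_i$ are the Chern roots of $\RHom(F,F)$, counted with sign. At $s=1$ the class \eqref{Ahat} is $\sqrt{\td}(T^\vir)$. Formula \eqref{ope} is the definition of Joyce's vertex algebra on the homology of the moduli stack \cite{GJT}, up to an orientation sign. So, up to that sign, integrating $\oint\cV$ maps Joyce's Lie algebra homomorphically to $\h$.

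\subsection{Wall-crossing}
Since $H^3_c(X,\Z)=0$, the stack of compactly supported complexes on $X$ is orientable \cite{Ka}; this extends \cite{JU}. An orientation is a choice of sign for each topological class. Direct sum respects orientations up to a sign cocycle $\varepsilon$, whose commutator is given by the Euler form \cite[Section 5]{Bo}.

The Euler form vanishes on the lattice of classes $(\beta,n)$ of dimension $\le1$. So there $\varepsilon$ is a coboundary and we can make it constant. Reversing all orientations changes this constant, and so reverses the bracket. We call orientations \emph{multiplicative} if $\varepsilon$ is constant, with the value that orders the product in (W3) below by increasing $\mu$.

For $\theta\in H^2(X,\R)$, call a 1-dimensional sheaf $F$ \emph{$\theta$-semistable} if $\chi(G)\le\theta\cdot[G]$ for all $G\subseteq F$, with equality for $G=F$. For $\omega$ ample and $\theta=\theta'+\mu\omega$, this says that $F$ is semistable of slope $\mu$ for the slope function $(\chi-\theta'\cdot\beta)/\omega\cdot\beta$.

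We use the two main theorems of Bojko-Kuhn-Liu-Thimm \cite[Section 1.2]{BKLT}, which prove a conjecture of \cite{GJT}. They need orientations, framing functors, the usual openness and boundedness of semistability, and properness of the fixed loci in the auxiliary spaces of framed sheaves. Here the framing functors are $F\mapsto H^0(F\otimes L)$. The auxiliary spaces are proper over the Chow variety, whose fixed locus is finite in each class.

\begin{Thm}[\cite{BKLT}]
Fix multiplicative orientations. For $\theta\cdot\beta=n$ there are classes in Joyce's Lie algebra whose images $W^\theta_{\beta,n}\in\h$ have the following properties.
\begin{enumerate}
\item[(W1)] If all $\theta$-semistable sheaves of class $(\beta,n)$ are stable, $W^\theta_{\beta,n}$ is the integral of $\oint\cV$ over the Oh-Thomas virtual cycle.
\item[(W2)] Suppose $F\otimes L$ is globally generated with no $H^1$ for all these semistable $F$. Let $P$ be the space of Joyce-Song pairs $\cO\to F\otimes L$, with its smooth map $\pi$ to the rigidified stack and the induced virtual cycle. Then
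\[
\chi(F\otimes L)\,W^\theta_{\beta,n}-\int_{[P]^\vir}e(T_\pi)\oint\cV
\]
is a linear combination of iterated brackets of at least two $W^\theta$, whose classes add up to $(\beta,n)$.
\item[(W3)] Work modulo curve classes of large degree. If $\omega$ is ample and $\theta'$ is close to $\theta$, then
\[
\exp\sum_{n=\theta\cdot\beta}W^\theta_{\beta,n}Q^\beta\ =\ \prod_{\mu\text{ increasing}}\exp\sum_{n=\theta\cdot\beta=(\theta'+\mu\omega)\cdot\beta}W^{\theta'+\mu\omega}_{\beta,n}Q^\beta .
\]
\end{enumerate}
\end{Thm}

By (W2), localisation and induction, $W^\theta_{\beta,n}$ is a sum of terms $W^\theta_{d,n}\in\h_d$ over the cycles $d$ of class $\beta$. Each depends only on the charts at the vertices of $I(d)$. It vanishes if no $\theta$-semistable sheaf has cycle $d$. Since the $\h_d$ are independent, (W3) holds cycle by cycle.

\subsection*{Signs}
The ratio of two multiplicative systems of orientations is a locally constant sign. It is multiplicative in direct sums, and hence in exact sequences. So on sheaves supported on edges it is determined by its values on the $\cO_e$ and on a point.

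Suppose first that $X=K_Y$ for a toric 3-fold $Y$, with projection $\pi$. The triangle
\[
\RHom_X(F,F)\to\RHom_Y(\pi_*F,\pi_*F)\to\RHom_Y(\pi_*F,\pi_*F\otimes K_Y)
\]
splits the deformation complex into dual halves and so orients it, as in \cite[Section 8]{OT}. The Euler form of $Y$ vanishes on sheaves of dimension $\le1$. So, after a universal change of sign, these orientations $o_Y$ are multiplicative. A point or a line bundle on an edge contributes $\eta\,e\big(\RHom_Y(F,F)-1\big)$ to the localisation formula, for a universal sign $\eta$. For $\cO_p$ and $\cO_e(m)$ respectively this is
\begin{equation}\label{oY}
\eta\sum_{j=1}^4\ep_j^{-1}\qquad\text{and}\qquad-\eta\,(-1)^{K_Y\cdot e}N_e,\qquad\text{where }\ N_e:=\frac{e(H^1(N_{e/X}))}{e(H^0(N_{e/X}))}.
\end{equation}
The first expression does not depend on $Y$.

On a general $X$ we twist by $(-1)^n$ if necessary, so that points contribute as in \eqref{oY}. Each edge has a neighbourhood of the form $K_Y$. So $\cO_e(m)$ contributes $\sigma_eN_e$, where the sign $\sigma_e$ is independent of $m$.

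\emph{From now on we multiply $W^\theta_{d,n}$ by $\prod\sigma_e^{d_e}$.} This preserves (W3) and makes $W^\theta_{d,n}$ independent of all choices. In particular it is unchanged on passing to a toric open set containing $d$, and
\begin{equation}\label{tensor}
W^{\theta+L}_{d,\,n+L\cdot d}=e^{\partial_L}W^\theta_{d,n}.
\end{equation}
Lemma \ref{signs} will show that, for the 4-folds of Theorem \ref{A}, this normalisation is just a change of orientations.

Put $J_{d,n}:=\vac{W^\theta_{d,n}}$. By (W3), \eqref{tensor} and Lemma \ref{trace}, it is independent of $\theta$ and periodic in $n$. Its value at $s=0$ is $W^\theta_{d,n}|_0$.

\subsection{Commuting operators}
Fix a primitive $r$th root of unity $\xi$; the reader may take $r=1$ until Section \ref{roots}. Let $\xi^L$ be the automorphism $Q^d\mapsto\xi^{L\cdot d}Q^d$. For $L$ ample, imitating the quantum difference operators of Okounkov-Smirnov \cite{OS}, set
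\[
\bM_L:=\prod_{0\le\mu<1}\exp\Big(\sum_{n=\mu L\cdot d}\xi^n\,W^{\mu L}_{d,n}\,Q^d\Big)\cdot e^{\partial_L}\,\xi^L .
\]

\begin{Lemma}
$\bM_L\bM_{L'}=\bM_{L\otimes L'}$.
\end{Lemma}

\begin{proof}
Modulo cycles of large degree, the walls $\theta\cdot d=n$ are locally finite. To a polygonal path with ample tangent vectors, attach the ordered product of the factors $\exp\sum\xi^nW^\theta_{d,n}Q^d$ along it. By (W3) the product is unchanged by small deformations of the path. The space of such paths with given ends is connected, so the product depends only on the chambers containing the ends.

The product in $\bM_L$ belongs to a path from $\theta_0$ to $\theta_0+L$, where $-\theta_0$ is small and ample. By \eqref{tensor}, conjugation by $e^{\partial_L}\xi^L$ translates paths by $L$.
\end{proof}

So $\bM$ extends to a homomorphism on all line bundles. The elements $\bM_L^r$ are unipotent. The elements $\bM_L\exp(-\frac1r\log\bM_L^r)\in\exp(\n)\,\xi^L$ form a finite group. Finite groups have no higher cohomology in characteristic 0, so after conjugating by an element of $\exp\n$ we may assume these elements are the $\xi^L$. Now define
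\begin{equation}\label{Adef}
\bA_L:=\Psi_r^{-1}\log\bM_L^r=\partial_L+\sum\nolimits_dA_{L,d}\,Q^d,\qquad A_{L,d}\in\h_d .
\end{equation}
These commute, are additive in $L$, and may be taken to have degree $-1$. The coefficients of $d$ lie in $\frac1r\Z$. But $\log\bM^r_L$ commutes with every $\xi^{L'}$, so only those $d$ occur with $L'\cdot d\in\Z$ for all $L'$. We call such cycles \emph{allowed}. By Lemma \ref{trace},
\begin{equation}\label{Avac}
\vac{A_{L,d}}(r\ep)=(L\cdot d)\;r^2\,\mean_n\big(\xi^nJ_{rd,n}(\ep)\big),
\end{equation}
where $\mean_n$ is the average of a periodic function of $n$.

For an edge $e$ with ends $p,q$, let $\bar A_e$ be the image of $A_{L,e}/(L\cdot e)$ in
\[
\h_e/\partial_p\h_e=\h_p(1/\ep_{p,e})\hot\h_q(1/\ep_{q,e}).
\]
It depends only on the two charts meeting $e$. When $r=1$ we can compute it. Define
\begin{equation}\label{Vdef}
\sV_j:=\oint\exp\big(\ep_j^{-1}f_j(\partial)\,u\big),\qquad f_j(k):=\frac{\big(\prod_{i=1}^4S(\ep_ik)\big)^{1/2}}{S(\ep_jk)} .
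\end{equation}
The only semistable sheaves with cycle $e$ are the $\cO_e(m)$. If $e$ has direction $j$ at $p$, the Koszul resolution shows that the factor of $\cV(\cO_e(m))$ at $p$ is a translate of the density in \eqref{Vdef}. So
\begin{equation}\label{Ae}
\bar A_e=N_e\,\sV_{p,e}\otimes\sV_{q,e}\qquad\text{when }r=1 .
\end{equation}

\section{Stable maps}\label{maps}
The double ramification cycle $\DR_g(a_1,\dots,a_n)$ is a polynomial of degree $\le2g$ on the hyperplane $\sum a_i=0$, and $\DR_g(0,\dots,0)=(-1)^g\lambda_g$ \cite{JPPZ,Sp}. Let $\Theta_g(a)$ be its part of degree $2g$. The untwisted case of \cite[Theorem 6.1]{BMP} recovers the cycle from this part:
\begin{equation}\label{top}
\DR_g(a)=\sum_{m=0}^g\frac1{2^mm!}\,(j_m)_*\,\Theta_{g-m}(a,k_1,-k_1,\dots,k_m,-k_m)\Big|_{k_i^l\mapsto-\frac{b_{l+2}}{l+2}}.
\end{equation}
Here $j_m$ glues the last $m$ pairs of points, and the substitution applies to all $l\ge0$.

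We will need to modify Gromov-Witten theory. Choose constants $c_{e,k}\in K$ for each edge $e$ and each $k\ge1$. In the localisation formula \cite{GP}, multiply the contribution of a fixed locus by $c_{e,k}$ for each component covering $e$ with degree $k$. Let $[\Mbar_{g,n}]_d^c$ be the sum over the fixed loci with image cycle $d$. These factors are multiplicative under gluing and unchanged by forgetting points, so we still have a cohomological field theory with unit.

Let $\mathbf u\in H_\T^*(X)\otimes\cA$ restrict to $u_p$ at each $p$. With $a_i$ acting as $\partial$ on the $i$th copy of $\mathbf u$, define
\[
B^c_d:=\sum_{g,n}\frac1{n!}\oint\int_{[\Mbar_{g,n}]^c_d}\Theta_g(a)\prod_{i=1}^n\mathrm{ev}_i^*\mathbf u,\qquad
\bB^c_L:=\partial_L+\sum_d(L\cdot d)B^c_d\,Q^d .
\]
In the unstable range we take $\Theta_0=1$ and $\Theta_1=0$. Forgetting a point with $a_i=0$ gives $\partial B^c_d/\partial u_p=z_p(d)B^c_d$, so $B_d^c\in\h_d$. We omit $c$ when all $c_{e,k}=1$.

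At one vertex, for $t=(t_1,t_2,\dots)$ with $t_j\in K$, define
\[
\Xi_g(t):=\prod_{j=1}^4\Lambda(\ep_j)\cdot\exp\sum_{j\ge1}t_j\ch_{2j-1},
\]
where $\ch$ is the Chern character of the Hodge bundle, and
\[
\sH_t(z):=\oint\Big(1+zu+\sum_{2g+n\ge2}\frac{z^2}{n!}\int_{\Mbar_{g,n+1}}\frac{\Theta_g(0,a_1,\dots,a_n)\,\Xi_g(t)}{1-z\psi_0}\,u^n\Big).
\]
The string equation gives $\sH_t(z)\in\h(z)$. The genus $g$ term is the part of order $2g$. We write $\sH^p(z)$ for $\sH_0(z)$ at the vertex $p$.

\begin{Prop}\label{gw}
\begin{enumerate}
\item[(a)] The $\bB^c_L$ commute. For fixed $t$, the $\sH_t(z)$ commute.
\item[(b)] $\vac{B_d}=\GW_d:=\sum_gs^{2g}\int_{[\Mbar_g]_d}(-1)^g\lambda_g$, and
\[
\vac{\sH_t(z)}=1+\sum_{g\ge1}s^{2g}z^2\int_{\Mbar_{g,1}}\frac{(-1)^g\lambda_g\,\Xi_g(t)}{1-z\psi}.
\]
\item[(c)] Modulo $\partial_p$ we have $B^c_e=c_{e,1}N_e\,\sH^p(1/\ep_{p,e})\otimes\sH^q(1/\ep_{q,e})$.
\end{enumerate}
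\end{Prop}

\begin{proof}
(a) Buryak-Rossi \cite{BR} attach commuting operators to any cohomological field theory with unit. Their coefficients are the integrals over $\DR_g(0,a)$ with one descendent at the point $0$. They are normally ordered in variables $\mathsf p_a$ with $[\mathsf p_a,\mathsf p_{-a}]$ equal to $\hbar a$ times the inverse metric, and $\hbar$ counts the genus.

The genus $g$ part of a commutator is a sum of terms with $m\ge1$ contractions and $g=g_1+g_2+m-1$. Each is a sum, over positive $k_i$ with $\sum k_i=|A|$, of $\pm k_1\cdots k_m/m!$ times two such integrals. Here $A$ is the sum of the $a_i$ in the first integral. Rescale all the $a_i$ by a large integer. The leading term, of degree $2g+1$, is obtained by replacing $\DR$ by $\Theta$ and the sum by an integral. Since
\[
\int_{\sum k_i=A}\ \prod k_i^{n_i+1}=\Res_x\,e^{Ax}\prod\frac{(n_i+1)!}{x^{n_i+2}},
\]
this leading term is the bracket in $\h$. So the top degree parts commute in $\h$.

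For the theory $\Xi_g(t)/\kappa$ they are the coefficients of $\sH_t(z)/\kappa$. For the modified theory of $X$ and the insertion $c_1(L)$, the divisor equation gives $\bB^c_L$. In both cases we have ignored terms of length $\le1$, which are central.

(b) The covariance in $\vac{\,\cdot\,}$ is the diagonal class of $X$ times the substitution in \eqref{top}. So both formulae follow from \eqref{top} with $a=0$ and the gluing axiom.

(c) Localise. Modulo $\partial_p$, the $a_i$ over each end of $e$ sum to zero. So $\Theta$ restricts to the product of the classes $\Theta(0,a)$ of the two ends. The terms $1+zu$ account for unstable ends.
\end{proof}

The constant term $N^c_d:=B^c_d|_0$ is the usual genus 0 sum over trees, weighted by $1/|\mathrm{Aut}|$. A degree $k$ cover $f$ of an edge $e$ contributes $c_{e,k}$ times the nonzero factor
\begin{equation}\label{edge}
\mathsf e(e,k):=\frac{e(H^1(f^*T_X))}{k\cdot e(H^0(f^*T_X)^{\mathrm{mov}})}.
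\end{equation}
Its flag at $p$ has $z=k/\ep_{p,e}$. A vertex over $p$ with $n$ flags contributes
\begin{equation}\label{vert}
\kappa_p^{n-1}\,z_1\cdots z_n\,(z_1+\dots+z_n)^{n-3}.
\end{equation}

\section{The vertex}\label{vertex}
Throughout this Section there is one vertex. Our aim is to conjugate the $\sV_j$ of \eqref{Vdef} to the $\sH_0(1/\ep_j)$. The $\sV_j$ are versions of the integrals of motion of \cite{FKSW} and the screening charges of \cite{KN}.

\begin{Lemma}\label{commV}
The $\sV_j$ commute.
\end{Lemma}

\begin{proof}
Put $\nu:=\ep_1+\ep_2$. The contractions between the densities of $\sV_1$ and $\sV_2$ give the factor
\[
\exp\big(\ep_3\ep_4\,S(\ep_3\partial_x)S(\ep_4\partial_x)\,x^{-2}\big)=1+\frac{\ep_3\ep_4}{x^2-\nu^2/4}.
\]
So the bracket is a multiple of the difference of the two functionals
\[
\oint\exp\big(\ep_1^{-1}e^{\pm\nu\partial/2}f_1(\partial)u+\ep_2^{-1}f_2(\partial)u\big).
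\]
Their densities are translates of one another, because
\[
\frac{e^{\pm(\alpha+\beta)}}{\sinh\alpha}+\frac1{\sinh\beta}=\frac{e^{\pm\beta}\sinh(\alpha+\beta)}{\sinh\alpha\,\sinh\beta}.\qedhere
\]
\end{proof}

We use the following standard facts about Hodge classes \cite{FP,CMW,Bu}. The class $\ch_{2g-1}$ vanishes in genus $<g$, and $(2g-1)!\,\ch_{2g-1}=(-1)^{g-1}\lambda_g\lambda_{g-1}$ in genus $g$. For $g\ge2$, the classes $\lambda_g\lambda_{g-1}\lambda_{g-2}$ and $\lambda_g\ch_{2g-3}$ are nonzero multiples of the point class of $\Mbar_g$. Finally
\[
\int_{\DR_g(0,a,-a)}\psi_0\,\lambda_g\lambda_{g-1}=\frac{|b_{2g}|}{(2g)!}\,a^{2g}.
\]
So adding $(2g-1)!\,\tau$ to $t_g$ changes $\sH_t(z)$ only in orders $\ge2g$, and the change of lowest weight is
\begin{equation}\label{yg}
\tau z^3y_g,\qquad y_g:=\frac{\kappa^g\,b_{2g}}{2\,(2g)!}\oint u\,u^{(2g)} .
\end{equation}

\subsection{Fermions}
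Adjoin $\sqrt\kappa$ and put $J=u/\sqrt\kappa$. The boson-fermion correspondence \cite{Kac} identifies $\cA$ with the charge zero part of the completed exterior algebra on the derivatives of $\psi^*,\psi$, so that $J=\psi^*\psi$. Write $x_i$ for $\partial$ acting on the $i$th $\psi^*$, and $-y_i$ for $\partial$ acting on the $i$th $\psi$. Set $\pi_k:=\sum_i(x_i^k-y_i^k)$.

Then $\h=\prod_m\h^m$. The \emph{$m$-body part} $\h^m$ consists of the series in $x_1,\dots,x_m,y_1,\dots,y_m$ which alternate in each set of variables, modulo $\pi_1$. Weight is $m$ plus polynomial degree. We need three facts.
\begin{itemize}
\item The one-body element $x^k$ acts on each $\h^m$ as multiplication by $\pi_k$.
\item $\partial/\partial J$ acts as $\sum(\partial_{x_i}+\partial_{y_i})$ plus a term which lowers $m$ by 1.
\item With $\zeta:=z\sqrt\kappa$, the density $\exp(\zeta S(\zeta\partial)J)$ is $1$ plus the one-body density $\zeta e^{\zeta(x+y)/2}$.
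\end{itemize}
Let $\sF(z):=\oint\exp(\zeta S(\zeta\partial)J)$. By \cite[Theorem 1]{BSSZ}, this is what $\sH(z)$ becomes when $\Xi_g$ is replaced by $\kappa^g$. Its $z^3$ coefficient $\sF_3:=\oint u^3/6$ acts as $\frac12\kappa^{3/2}\pi_2$. The kernel of $\ad\sF_3$ is $\h^0\oplus\h^1$.

For $f\in\h$, let $\Delta(f)$ be its two-body part evaluated at
\[
(x_1,x_2)=(y_1,y_2)=(k/2,-k/2).
\]
It vanishes on $\h^1$ and on $[\h^1,\h]$. Multiplying by $\partial^iJ$ agrees with the exterior product up to terms with fewer bodies. So we can normalise $\Delta$ such that, for any even series $\mu$ with $\mu(0)=0$,
\begin{equation}\label{Delta}
\Delta\Big(\oint J\,\mu(\partial)J\Big)=\mu(k),\qquad
\Delta\Big(\oint e^{\zeta S(\zeta\partial)J}\,\mu(\partial)J\Big)=\zeta\mu(k).
\end{equation}

\subsection{Commuting pairs}
The next result is a quantum analogue of the Hodge universality conjecture of \cite{DLYZ}, for which see \cite{HI}.

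\begin{Prop}\label{univ}
Let $z\ne w$ be nonzero. Suppose $A\in\h(z)$ and $B\in\h(w)$ commute and have constant term $1$. Then there are unique $P\in\h^+$ and $t$ such that $e^{\ad P}A=\sH_t(z)$.

Moreover $e^{\ad P}$ takes any element of $\h(z')$ which commutes with $A$ and has constant term $1$ to $\sH_t(z')$.
\end{Prop}

\begin{proof}
The last claim follows from the first, by Lemma \ref{hopf}(b).

Elements of weight $\le2$ are central. Modulo these, $A/z^3$ and $B/w^3$ both begin with $\sF_3$. So $C:=B/w^3-A/z^3$ begins with a term $C_4$ of weight 4 which commutes with $\sF_3$. It contains $(w-z)\oint u^4/24$, so it is a nonzero multiple of the one-body element $x^3$.

Suppose inductively that $A$ and $\sH_t(z)$ agree in weights $<N$, where $N\ge4$. Let $\alpha$ be the weight $N$ part of $(A-\sH_t(z))/z^3$. Both terms lie in $\h(z)$, so $\partial\alpha/\partial u=0$.

Let $\gamma$ be the difference between $C$ and its analogue for the pair $\sH_t(z),\sH_t(w)$. If the lowest term of $\gamma$ had weight $\le N$, it would commute with $\sF_3$ and be killed by $\partial/\partial u$. But $\partial/\partial u$ is injective on the one-body elements of weight $\ge2$. So $\gamma$ begins in weight $\ge N+1$. Comparing the two commutation relations in weight $N+3$ gives
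\[
[\sF_3,\gamma_{N+1}]+[\alpha,C_4]=0 .
\]

For $m\ge3$, the functions $\pi_1,\pi_2,\pi_3$ are part of a set of free generators of the ring of polynomials symmetric in the $x_i$ and in the $y_i$. So $\pi_2$ divides the $m$-body part of $\alpha$. Thus in the cokernel of $\ad\sF_3$ only the parts of $\alpha$ with $m\le2$ survive.

The operator $\partial/\partial u$ acts on this cokernel. So the two-body part of $\alpha$ there is translation invariant. It is therefore a multiple of $(x_1-x_2)^{N-3}(y_1-y_2)$, and vanishes if $N$ is odd. If $N=2g+2$, the same holds for $y_g$, and $\Delta(y_g)\ne0$ by \eqref{Delta}. So by \eqref{yg} we can change $t_g$ to remove the two-body part. The one-body part is then killed by $\partial/\partial u$, so it vanishes too.

Hence $\alpha=[\sF_3,P_{N-2}]$ for some $P_{N-2}$. Now $\partial P_{N-2}/\partial u$ commutes with $\sF_3$, so it is one-body. Adding a one-body element to $P_{N-2}$ makes it zero, and then $P_{N-2}\in\h^+$. These are linear equations over $K$, so we do not need $\sqrt\kappa$ to solve them. Conjugating $A$ and $B$ by $e^{P_{N-2}}$ completes the induction.

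For uniqueness, suppose $e^{\ad P}\sH_t(z)=\sH_{t'}(z)$. In the lowest weight affected by $P$ or $t'-t$ we get $[P_{N-2},\sF_3]=\tau y_g$. Applying $\Delta$ gives $\tau=0$. Then $P_{N-2}$ is one-body and killed by $\partial/\partial u$, so it is zero.
\end{proof}

\subsection{Identifying the Hodge class}

\begin{Thm}\label{vthm}
There is a $P\in\h^+$ such that $e^{\ad P}\sV_j=\sH_0(1/\ep_j)$ for $j=1,\dots,4$.
\end{Thm}

\begin{proof}
Lemma \ref{commV} and Proposition \ref{univ} give $P$ and $t$ with $e^{\ad P}\sV_j=\sH_t(1/\ep_j)$ for all $j$. The $\sV_j$ have degree 0, so uniqueness shows that each $t_g$ is homogeneous of degree $1-2g$. Suppose $t\ne0$ and let $g$ be least with $t_g\ne0$.

\emph{Step 1: $\kappa^{\min(g,2)}t_g$ is a polynomial.}
Put $z=1/\ep_1$ and $R=\C[\ep][z]$. Up to order $2g$ we have
\[
e^{\ad P}\sV_1=\sH_0(z)+t_gY,
\]
where $Y$ is the genus $g$ term of $\sH_0(z)$ with $\ch_{2g-1}$ inserted. The functionals $\sV_1,\sH_0(z),Y$ and the bracket $\kappa^{-1}[\ ,\ ]$ are defined over $R$.

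After rescaling $u$ by $z$, the injection $X^z$ of Lemma \ref{hopf}(c) is a unit times a map defined over $\C$. So in each order it is split over $R$, with free cokernel. By induction on the order, $\kappa P$ is defined over $R$ in orders $\le2g-2$. The equation in order $2g$ then shows that the class of $t_gY$ in the cokernel is defined over $R$.

Taking the term of length 2 is well defined on the cokernel, by Lemma \ref{hopf}(c). With \eqref{yg} this gives $\kappa^gt_g\in R$.

Now let $g\ge3$. Since $\lambda_g^2=\lambda_g\lambda_{g-1}^2=0$, the functional $Y$ is divisible by $\ep_4^2$. At $\ep_4=0$ the Hodge class in $Y/\ep_4^2$ is a nonzero multiple of $\lambda_g\lambda_{g-1}\lambda_{g-2}$, so we may fix a smooth curve $\Sigma$. There $\Theta_g$ is the pullback of a point by the Abel-Jacobi map $\Sigma^n\to\mathrm{Jac}\,\Sigma$. This vanishes for $n<g$ and has degree $g!\prod a_i^2$ for $n=g$. So the term of least length in $Y/\ep_4^2|_{\ep_4=0}$ is a nonzero multiple of $\oint(u'')^g$. By Lemma \ref{hopf}(c) its class in the cokernel is nonzero. Hence $\ep_4^2t_g$ has no pole along $\ep_4=0$.

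The same argument applies with the four weights permuted, which completes Step 1.

\emph{Step 2: $t_g$ is divisible by $\nu^2$, where $\nu=\ep_1+\ep_2$.}
Work in weights $\le2g+2$. There
\[
e^{\ad P}\sV_1=\sH_0(z)+\frac{t_g\,z^3y_g}{(2g-1)!}.
\]
Only the terms of $P$ of order $\le2g-2$ contribute, so everything is regular along $\nu=0$. Modulo $\nu$ we have $\sV_1=\sF(z)$ by inspection, and $\sH_0(z)=\sF(z)$ by Mumford's relation. So the uniqueness argument of Proposition \ref{univ} shows that $t_g$, and the terms of $P$ which contribute, vanish modulo $\nu$. Modulo $\nu^2$ the left hand side is therefore $\sV_1+[P,\sF(z)]$. Since $\Delta(y_g)\ne0$, it suffices to prove
\begin{equation}\label{first}
\Delta(\sH_0(z))\equiv\Delta(\sV_1)\pmod{\nu^2}.
\end{equation}

Put $\eta_j:=\nu\,(\ep_1^{-2j}-\ep_3^{-2j})$. In genus $h$ we have
\[
\Xi_h(0)=\kappa^h\exp\Big(-\sum_{i,j}(2j-2)!\,\ep_i^{1-2j}\ch_{2j-1}\Big)\equiv\kappa^h\Big(1+\sum_j(2j-1)!\,\eta_j\ch_{2j-1}\Big).
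\]
Thus $\sH_0(z)\equiv\sF(z)+\sum\eta_jY_j(z)$, where $Y_j(z)$ is made from $\kappa^h(2j-1)!\ch_{2j-1}$. For dimension reasons the $z^3$ coefficient of $Y_j(z)$ is exactly $y_j$. Differentiating Proposition \ref{gw}(a) gives $[\sF_3,Y_j(z)]=[\sF(z),y_j]$. On two-body parts this reads
\[
\tfrac12\kappa^{3/2}\,\pi_2\,Y_j(z)=\zeta\sum\nolimits_i\big(e^{\zeta x_i}-e^{\zeta y_i}\big)\cdot y_j .
\]
Dividing by $\pi_2$ gives $\Delta(Y_j(z))=z^3S(\zeta k)\Delta(y_j)$. Hence
\[
\Delta(\sH_0(z))\equiv\tfrac12z^3\kappa\,S(\zeta k)\,\phi(k),\qquad\phi(k):=\sum_j\frac{b_{2j}}{(2j)!}\,\eta_j\kappa^jk^{2j}.
\]

On the other side, write $f_1(k)=S(\zeta k)(1+\mu(k))$. We have $\log S(y)=\sum_jb_{2j}y^{2j}/\big(2j\,(2j)!\big)$ and $\zeta^2=\ep_2\ep_3\ep_4/\ep_1$. Substituting $\ep_2=\nu-\ep_1$ and $\ep_4=-\nu-\ep_3$,
\[
\tfrac12\big(\ep_2^{2j}+\ep_3^{2j}+\ep_4^{2j}-\ep_1^{2j}\big)-\zeta^{2j}\equiv jz\nu\big(\ep_3^{2j}-\ep_1^{2j}\big)\equiv jz\kappa^j\eta_j .
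\]
So $\mu\equiv\frac12z\phi$. By \eqref{Delta}, $\Delta(\sV_1)\equiv\zeta^2S(\zeta k)\mu(k)$. This proves \eqref{first}.

\emph{Step 3.}
By Step 1, $\kappa^{\min(g,2)}t_g$ is a polynomial of degree at most 5. By Step 2 and symmetry it is divisible by $\prod_{j=2}^4(\ep_1+\ep_j)^2$, which has degree 6. So $t_g=0$, a contradiction.
\end{proof}

\section{Reconstruction}\label{recon}
We return to $X$ and the operators \eqref{Adef}. Consider the following statement.
\begin{itemize}
\item[(V$_\xi$)] There are $P_p\in\h_p^+$, depending only on the weights at $p$, such that
\[
e^{\ad(P_p+P_q)}\bar A_e=N_e\,\sH^p(1/\ep_{p,e})\otimes\sH^q(1/\ep_{q,e})
\]
for every conifold edge $e$, with ends $p,q$.
\end{itemize}
For $\xi=1$ it holds by \eqref{Ae} and Theorem \ref{vthm}. We prove it in general in Section \ref{roots}. In this Section and the next we assume it, and replace $\bA_L$ by its conjugate under $\exp\sum P_p$.

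Define constants $c_{e,k}$ recursively in $k$ by
\begin{equation}\label{cdef}
A_{L,ke}\big|_0=(L\cdot ke)\,N^c_{ke}.
\end{equation}
This is possible because the tree with a single edge has nonzero weight. The constants depend only on the two charts meeting $e$. We have $c_{e,1}=1$ if $e$ is a conifold edge or if $\xi=1$.

\begin{Prop}\label{rec}
There is a $G\in\exp\n$ such that $G\bA_LG^{-1}=\bB^c_L$ for all $L$.
\end{Prop}

\begin{proof}
We use only allowed cycles. Call $d$ \emph{solved} if the claim holds modulo all $Q^{d'}$ with $d'\not\le d$.

Fix an ample $\omega$. By Lemma \ref{free}, $\partial_\omega$ is injective on each $\h_d$. So $\bB^c_\omega$ has zero centraliser in $\n$, and in each of its truncations. Therefore $G$ is unique, and it is enough to conjugate $\bA_\omega$ to $\bB^c_\omega$. It follows that the solutions for different cycles are compatible. It also follows that whether $d$ is solved depends only on the union $U$ of the charts at the vertices of $I(d)$.

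We use induction on $|d|$, for all $X$ at once. We may assume the two families agree in all cycles smaller than $d$. Let $\sD_L\in\h_d$ be their difference in the cycle $d$. Since both families commute,
\begin{equation}\label{cocycle}
\partial_L\sD_{L'}=\partial_{L'}\sD_L .
\end{equation}
We must show that $\sD_\omega\in\partial_\omega\h_d$. If $d$ is a conifold edge, this follows from (V$_\xi$) and Proposition \ref{gw}(c). For each value of $|d|$ we treat the remaining cycles in the following order.

\emph{Case 1: some $\partial_L$ is not a $K$-multiple of $\partial_\omega$ on $\h_d$.}
Then $\partial_\omega,\partial_L$ is a regular sequence on $\h_d$ by Lemma \ref{free}, and \eqref{cocycle} gives the claim.

\emph{Case 2: every $\partial_L$ is a multiple of $\partial_\omega$ on $\h_d$.}
This means that each function $p\mapsto L_p$ on $I(d)$ is a linear combination of $1$ and $\omega_p$. Choose an edge of $d$. The cones of its two ends have five rays between them. The toric divisor of any other ray has weight 0 at both ends, so it has weight 0 on all of $I(d)$. So the fan of $U$ has only these five rays. Hence $U$ is the total space of a bundle $\bigoplus\cO(n_j)$ over $\PP^l$, with $1\le l\le3$ and $\sum n_j=-l-1$.

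Fix $p\in I(d)$, and a $j$ with $n_j\le0$. The $j$th fibre direction at $p$ corresponds to a facet of the cone of $p$, and the whole fan of $U$ lies on one side of this facet. Glue a new cone to the other side, so as to turn this direction into a conifold edge $e'$ ending at a new vertex $p'$. The result $U^+$ is quasi-projective. It is obtained from $U$ by attaching a 2-cell, up to homotopy, so it satisfies our standing assumptions.

Work on $U^+$, and let $L'$ be the new toric divisor. Then $L'\cdot d=0$ and $L'\cdot e'=1$, and $\partial_{L'}$ is a multiple of $\partial_{p'}$. By \eqref{cocycle}, $\sD_{L'}=0$.

An allowed cycle smaller than $d+e'$ is either $\le d$, or $e'$, or $d'+e'$ with $0<d'<d$. In the last case $|d'+e'|\le|d|$ and we are in Case 1. So we may assume the two families agree in all these cycles except $d$. Their commutation relations in the cycle $d+e'$ then give
\[
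[B_{e'},\sD_\omega]\ \in\ \partial_\omega\h_{d+e'}+\partial_{p'}\h_{d+e'} .
\]
By Proposition \ref{gw}(c), the element $H:=\sH^p(1/\ep_{p,e'})$ therefore kills the class $\bar\sD$ of $\sD_\omega$ in $\h_d/\partial_\omega\h_d$.

If $l\ge2$, use the relations $\partial=\partial_\omega=0$ to eliminate $\partial_q,\partial_{q'}$ for two vertices other than $p$. This writes $\h_d/\partial_\omega\h_d$ as a tensor product with one factor $\cA_p(z_p(d))$, and $H$ acts on that factor. So $\bar\sD=0$ by Lemma \ref{hopf}(a).

If $l=1$, then $d=ke$ and $\bar\sD\in\h_p(z_p(d))\hot\h_q(z_q(d))$. The argument applies at both ends of $e$, and $\bar\sD|_0=0$ by \eqref{cdef}. So $\bar\sD=0$ by Lemma \ref{hopf}(b), applied to each factor in turn.
\end{proof}

Taking constant terms extends \eqref{cdef} to all cycles with integer coefficients. With \eqref{Avac} this gives
\begin{equation}\label{g0}
N^c_d(r\ep)=r^2\,\mean_n\big(\xi^n\,W_{rd,n}|_0\big).
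\end{equation}

\section{Flops}\label{flops}
It remains to show that $c_{e,k}=1$. By \eqref{g0} this is a question about genus 0.

Let $X'$ be a sum of line bundles over an edge $C'$. At one end $p'$ let the rays be $v_1,\dots,v_4$, with coordinates $x_j$ and tangent weights $\ep_j$, where $C'$ has direction 1. Put $v:=v_1+v_2-v_3$. Define $X$ by replacing the cone of $p'$ with
\[
\langle v,v_2,v_3,v_4\rangle\quad\text{and}\quad\langle v_1,v,v_3,v_4\rangle .
\]
The new vertices $p$ and $q$ have weights
\[
(\ep_1,\ \ep_2-\ep_1,\ \ep_3+\ep_1,\ \ep_4)\quad\text{and}\quad(\ep_1-\ep_2,\ \ep_2,\ \ep_3+\ep_2,\ \ep_4).
\]
They are joined by a conifold edge $E$, and $C'$ becomes an edge $C$ ending at $p$. If $C'$ has normal degrees $(n_2,n_3,n_4)$, then $C$ has $(n_2-1,n_3+1,n_4)$.

The 4-fold $X$ is quasi-projective and retracts onto $C\cup E$. Its Atiyah flop along $E\times\C$ contains $X'$ as an open set. The divisor $D$ of the ray $v$ has $D\cdot C=1$ and $D\cdot E=-1$.

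\subsection{Stable maps}

\begin{Lemma}\label{gwflop}
Let $k\ge1$ and suppose $c_{E,j}=1$ for all $j\le m$. If $m>k$ then $N^c_{kC+mE}=0$. If $m=k$ it equals $N^{c'}_{kC'}$, where $c'_{C',j}:=c_{C,j}$.
\end{Lemma}

\begin{proof}
Let $I$ be a nonempty set of flags at $p$ along $C$, of degrees $k_i$ with sum $k_I$. Let $N(I,m)$ be the sum over the trees of degree $m$ over $E$ which carry these flags, using the weights \eqref{edge} and \eqref{vert}. Let $N'(I)$ be the factor \eqref{vert} of the same flags at $p'$. We claim
\begin{equation}\label{claim}
N(I,m)=0\ \text{ for }m>k_I,\qquad N(I,k_I)=N'(I)\prod_{i\in I}\frac{\mathsf e(C',k_i)}{\mathsf e(C,k_i)}.
\end{equation}
The Lemma follows, by applying this to each maximal subtree over $E$ of a tree in $X$.

For one flag of degree $k$, put $\hbar=\ep_1/k$. The ratio $N(I,m)/N'(I)$ is the $m$th coefficient of the $J$-function of $E$ at $p$. By \cite{Gi} it is
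\[
\frac{\prod_{j=0}^{m-1}(\ep_1-j\hbar)(\ep_1+\ep_3-j\hbar)}{m!\,\hbar^m\prod_{j=1}^m(\ep_2-\ep_1+j\hbar)} .
\]
This vanishes for $m>k$. For $m=k$ it is $\prod_{j=1}^k(\ep_3+j\hbar)\big/\prod_{j=0}^{k-1}(\ep_2-j\hbar)$, which is $\mathsf e(C',k)/\mathsf e(C,k)$.

For larger $I$, fix distinct $i,j\in I$. Let $\mathsf v$ be the vertex factor \eqref{vert}, and let $Z$ denote the sum of the $z$ over a set of flags. Hurwitz's binomial identity says
\[
\big(z_i^{-1}+z_j^{-1}\big)\,\mathsf v(I)=\kappa\sum Z(I_1)Z(I_2)\,\mathsf v(I_1)\mathsf v(I_2),
\]
summed over $I=I_1\sqcup I_2$ with $i\in I_1$ and $j\in I_2$. Apply this at each vertex on the path from $i$ to $j$ in a tree, and add. The two flags of each edge on the path cancel, leaving
\[
\big(z_i^{-1}+z_j^{-1}\big)N(I,m)=\sum(d_1,d_2)\,N(I_1,m_1)\,N(I_2,m_2).
\]
Here $m_1+m_2=m$ and $d_a=k_{I_a}C+m_aE$, and
\[
(d_1,d_2):=\kappa_p\,z_p(d_1)z_p(d_2)+\kappa_q\,z_q(d_1)z_q(d_2).
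\]
The vanishing in \eqref{claim} follows by induction on $|I|$. For $m=k_I$, only the terms with $m_a=k_{I_a}$ remain. Direct calculation then gives $(d_1,d_2)=\kappa_{p'}k_{I_1}k_{I_2}/\ep_1^2$. So the recursion becomes Hurwitz's identity at $p'$, which proves the rest of \eqref{claim}.
\end{proof}

\subsection{Sheaves}

\begin{Lemma}\label{dtflop}
Let $k\ge1$. If $m>k$ then $W_{kC+mE,n}|_0=0$. If $m=k$ it equals $W_{kC',n}|_0$.
\end{Lemma}

\begin{proof}
We may choose $\theta$ with $0<\theta\cdot E<1/k$. Let $U$ be the union of the charts at $p$ and $q$, so that $U$ is $\cO(-1)^2\oplus\cO$ over $E$. The stable 1-dimensional sheaves supported on $E$ are the $\cO_E(j)$.

Call a sheaf $G$ supported on $C\cup E$ \emph{good} if $G|_U$ is globally generated and has no nonzero section supported on $E$. Since $H^1(U,\cO)=H^1(U,\cO(D))=0$, a good sheaf has $H^1(U,G)=0$. The kernel $G_0$ and cokernel $G_1$ of $G\to G(D)$ are supported on $E$, with $H^0(G_0)=0=H^1(G_1)$. So
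\begin{equation}\label{ineq}
D\cdot[G]=\chi(G_1)-\chi(G_0)=h^0(G_1)+h^1(G_0)\ \ge\ 0 .
\end{equation}
If equality holds, $H^0(U,G)\to H^0(U,G(D))$ is an isomorphism.

A $\theta$-semistable sheaf $F$ is good. Indeed, its subsheaves supported on $E$ have Harder-Narasimhan factors built from $\cO_E(j)$ with $j<0$, so they have no sections. Its quotients supported on $E$ are built from points and $\cO_E(j)$ with $j\ge0$. So $H^1(U,F(D))=0$ by the theorem on formal functions, and $F|_U$ is globally generated by Castelnuovo-Mumford regularity. Now \eqref{ineq} shows there is no such $F$ when $m>k$. This is the first claim.

Let $\Phi$ be the derived equivalence of the flop \cite{BO}. Let $F'$ be a pure sheaf with cycle $kC'$, given near $p'$ by a $\C[x_1,\dots,x_4]$-module $N$. Then $\Phi F'$ agrees with $F'$ away from $D$. Its restriction to $U$, pushed down to $E=\operatorname{Proj}\C[y_1,y_2]$, is the cokernel of the injection
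\[
x_1y_2-x_2y_1\ \colon\ N\otimes\cO_E(-1)\longrightarrow N\otimes\cO_E .
\]
So $\Phi F'$ is good, has cycle $k(C+E)$, and has $H^0(U,\Phi F')=N$ and $\chi(\Phi F')=\chi(F')$.

Conversely let $G$ be good with $D\cdot[G]=0$. The function $x_3$ is a section of $\cO(D)$ on $U$, so it acts on $H^0(U,G)\cong H^0(U,G(D))$. This module glues with $G|_{X\smallsetminus D}$ to give a pure sheaf $G'$ on $X'$. Evaluation gives a surjection $\Phi G'\to G$. Both sheaves have the same cycle and Euler characteristic, so it is an isomorphism.

Next we check that $F=\Phi F'$ is $\theta$-semistable if and only if $F'$ is semistable. One direction follows by applying $\Phi$ to the saturated subsheaves of $F'$. For the other, let $G\subset F$. The sections of $G|_U$ generate a good subsheaf of $G$. The quotient is supported on $E$ and has no sections, so has $\chi\le0$. So we may assume $G$ is good. By \eqref{ineq} its cycle is $l(C+E)-jE$ with $0\le j\le l\le k$. It lies in $\Phi G'$, where $G'\subset F'$ is the saturated subsheaf agreeing with $G$ at the generic point of $C$. Comparing sections over $U$ gives $\chi(G)\le\chi(G')$, with strict inequality if $j>0$. Since $j\,\theta\cdot E<1$, semistability of $F'$ gives $\chi(G)\le\theta\cdot[G]$.

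Thus $\Phi$ identifies the two stacks of semistable sheaves near the sheaves in question. It is the identity on a dense open subset of $X$, so it preserves the Calabi-Yau structures. Hence it preserves the self-dual obstruction theories \cite{BD}. It also identifies the spaces of pairs in (W2), if we take $L$ of large degree on $C'$ and its transform on $X$, which is trivial on $U$. Brackets have no constant term, so (W2) gives the second claim provided $\Phi$ preserves our normalised orientations.

Both systems of orientations are multiplicative, and $F'$ is an iterated extension of line bundles on $C'$. So it is enough to check the sign when $k=1$. In that case \eqref{g0} with $\xi=1$ and Lemma \ref{gwflop} give
\[
W_{C+E,n}|_0=N_{C+E}=N_{C'}=W_{C',n}|_0\ne0 .\qedhere
\]
\end{proof}

\begin{Prop}\label{c1}
All $c_{e,k}$ equal $1$.
\end{Prop}

\begin{proof}
First choose $C'$ so that $C$ is a conifold edge. Then $c_{C,1}=c_{E,1}=1$. Let $m\ge2$ and suppose $c_{E,j}=1$ for $j<m$. Then $N^c_{C+mE}=0$ by \eqref{g0} and Lemma \ref{dtflop}, while $N_{C+mE}=0$ by Lemma \ref{gwflop}. The difference is $c_{E,m}-1$ times the nonzero weight of a single tree. So the claim holds for conifold edges.

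For general $C'$, the same three results now give
\[
N^c_{kC'}=N^c_{k(C+E)}=N^{c'}_{kC'}\qquad\text{for all }k .
\]
Hence $c_{C',k}=c_{C,k}$ by induction on $k$. The moves $(n_2,n_3,n_4)\mapsto(n_2-1,n_3+1,n_4)$ and their permutations connect any triple with sum $-2$ to $(-1,-1,0)$.
\end{proof}

\section{Roots of unity}\label{roots}
Propositions \ref{rec} and \ref{c1} are now unconditional for $\xi=1$. We use this case to prove (V$_\xi$) for the others.

\begin{Lemma}\label{coni}
Let $E$ be a conifold edge whose trivial normal direction has weight $\ep_4$. For every $\xi$ we have $\vac{\bar A_E}=1/\big(\ep_4S(s\ep_4)\big)$.
\end{Lemma}

\begin{proof}
Semistable sheaves of class $(rE,n)$ exist only when $r|n$. So by \eqref{Avac} we must show that
\[
J_{rE,0}=\frac1{r^2\ep_4\,S(rs\ep_4)}.
\]
For $n=0$ these sheaves are the $\cO_E(-1)\boxtimes Z$, with $Z$ a sheaf of length $r$ on $\C$. They have no $\operatorname{Ext}^2$.

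In (W2) take $L=\cO(1)$. Then $P=\operatorname{Hilb}^r\C$ and $[P]^\vir=\pm[P]$. At its fixed point, $T_P$ has weights $\ep_4,\dots,r\ep_4$ and $T_\pi$ has weights $-\ep_4,\dots,-(r-1)\ep_4$. By \eqref{Ahat}, $\vac\cV=1/S(rs\ep_4)$ there. This gives the formula up to sign. The sign is fixed by \eqref{g0} for $\xi=1$ and the Aspinwall-Morrison formula $N_{rE}=1/r^3\ep_4$.
\end{proof}

\begin{Prop}\label{Vxi}
\textup{(V$_\xi$)} holds for every root of unity $\xi$.
\end{Prop}

\begin{proof}
For a conifold edge $E$ from $p$ to $q$, let $H_{p,E}$ be $\bar A_E/N_E$ with $u_q$ set to zero. By Lemma \ref{coni} it has constant term 1.

Any two conifold edges $E,E'$ leaving $p$ in different directions lie in a common 4-fold, constructed as $U^+$ was in Section \ref{recon}. Take the commutation relation of the $\bA_L$ in the cycle $E+E'$, modulo the $\partial$ of all three vertices. It gives $[\bar A_E,\bar A_{E'}]=0$. By Lemma \ref{hopf}(b),
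\[
\bar A_E=N_E\,H_{p,E}\otimes H_{q,E},
\]
the element $H_{p,E}$ depends only on the direction of $E$, and the four resulting elements at $p$ commute.

Proposition \ref{univ} conjugates these four to the $\sH_t(1/\ep_j)$. By uniqueness each $t_g$ is a symmetric rational function of the weights, of degree $1-2g$. We must show that $t=0$. Lemma \ref{coni}, applied to $\xi$ and to $1$, gives
\begin{equation}\label{fe}
\vac{\sH_{t(p)}(z)}\vac{\sH_{t(q)}(-z)}=\vac{\sH^p(z)}\vac{\sH^q(-z)},\qquad z=1/\ep_{p,E}.
\end{equation}

Suppose $g$ is least with $t_g\ne0$. The class $\lambda_h\ch_{2j-1}$ vanishes in genus $h\le j$, and $\lambda_{g+1}\ch_{2g-1}$ is a nonzero multiple of the point class of $\Mbar_{g+1}$. So by Proposition \ref{gw}(b), the first effect of $t$ on $\vac{\sH_t(z)}$ is a nonzero constant times $s^{2g+2}z^3\kappa^{g+1}t_g$. Thus \eqref{fe} says that $\rho:=\kappa^{g+1}t_g$ takes the same value at $p$ and $q$:
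\[
\rho(\ep_1,\ep_2,\ep_3,\ep_4)=\rho(-\ep_1,\ \ep_2+\ep_1,\ \ep_3+\ep_1,\ \ep_4).
\]
Compose this with the same relation with 3 and 4 exchanged. It shows that $\rho$ is invariant under adding $(0,0,\ep_1,-\ep_1)$. As $\rho$ is rational, it is then invariant under all translations along $(0,0,1,-1)$. By symmetry it is constant. But it has degree $2g+5$, so it is zero. This is a contradiction.
\end{proof}

Propositions \ref{rec}, \ref{c1} and \ref{Vxi} together give the following, which contains Theorem \ref{C}.

\begin{Thm}\label{main}
For every root of unity $\xi$ there is an element $G$ of the group $\exp\big(\bigoplus_p\h_p^+\ltimes\n\big)$ such that $G\bA_LG^{-1}=\bB_L$ for all line bundles $L$ on $X$.\qed
\end{Thm}

Apply $\vac{\,\cdot\,}$, using \eqref{Avac} and Proposition \ref{gw}(b). For $\xi$ of order $r$ we get
\begin{equation}\label{fourier}
\mean_n\big(\xi^nJ_{d,n}(\ep)\big)=r^{-2}\,\GW_{d/r}(r\ep),
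\end{equation}
where the right hand side is zero unless $r|d$. Define $\Omega_d$ recursively by the first of the formulae
\begin{equation}\label{final}
\GW_d(\ep)=\sum_{k|d}\frac1{k^2}\,\Omega_{d/k}(k\ep),\qquad
J_{d,n}(\ep)=\sum_{k|(d,n)}\frac1k\,\Omega_{d/k}(k\ep).
\end{equation}
By \eqref{fourier}, the two sides of the second formula are periodic functions of $n$ with the same Fourier coefficients. So it holds too. In particular $\Omega_d=J_{d,1}$.

Finally we account for the signs $\sigma_e$ of Section \ref{sheaves}.

\begin{Lemma}\label{signs}
For $X$ as in Theorem \ref{A}, the sign $\prod\sigma_e^{d_e}$ depends only on the class of $d$ in $H_2(X,\Z)$.
\end{Lemma}

\begin{proof}
A local curve has only one edge, so let $X$ be semi-projective. It retracts onto the union of its compact toric subvarieties, which is paved by affine spaces. So the relations between edges in $H_2(X,\Z)$ are generated by linear equivalences on compact toric surfaces $\Sigma\subset X$ \cite{FMSS}.

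Such a surface has a neighbourhood of the form $K_Y$. The ratio of our orientation to $o_Y$ is constant on each linear system in $\Sigma$. So by \eqref{oY}, on the edges of $\Sigma$ the sign $\sigma_e$ is $-\eta$ times a character of $H_2(\Sigma,\Z)$.

Since $\eta$ is universal, one example determines it. Take $X=K_\Sigma\times\C$, where $\Sigma$ is $\PP^1\times\PP^1$ blown up at a fixed point, and let $\beta$ be the class of a fibre. Its cycles are a smooth fibre $e$ and a broken fibre $e_1+e_2$. By \eqref{final},
\[
\int_{[\Mbar_0(X,\beta)]^\vir}1=N_e+N_{e_1+e_2},\qquad
\int_{[M_\beta]^\vir}1=\sigma_eN_e+\sigma_{e_1}\sigma_{e_2}N_{e_1+e_2}.
\]
Both moduli spaces are proper over $\C$, so neither integral has a pole along the weight of the base of the fibration. But $N_e$ has such a pole. Hence $\sigma_e=\sigma_{e_1}\sigma_{e_2}$, which gives $-\eta=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
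By Lemma \ref{signs} we can change the orientations by a character of $H_2(X,\Z)$ to make every $\sigma_e=1$. Set $s=1$. By \eqref{Ahat}, the sum of the $J_{d,n}$ over the cycles of class $\beta$ is $\DT_{\beta,n}$. For $n=1$ it is $\Omega_\beta$, by (W1) and the localised Riemann-Roch formula of \cite[Section 7]{OT}. Summing \eqref{final} over these cycles gives both theorems.
\end{proof}

\end{document}
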